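# Sharp restrictions on topological change along the mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how large the Gaussian density of a singularity must be for it to alter the topology of a mean curvature flow in a given degree. The bounds hold for every smooth closed hypersurface in $\mathbb R^{n+1}$, in every dimension and with no assumption on the singularities, and they are attained by cylinders. As a consequence, a closed hypersurface with non-trivial $k$th homology, $1\le k\le n/2$, has entropy greater than that of $\mathbb R^k\times\mathbb S^{n-k}$, and an aspherical one has entropy greater than $\sqrt{2\pi/e}$. These constants are optimal. The proof combines Morse theory on a graphical approximation of the flow with a Liouville theorem for ancient graphs.

## 1. Introduction

A closed hypersurface in $\mathbb R^{n+1}$ moving by mean curvature keeps its topology until it becomes singular. The level set flow continues the evolution past that time, and one would like to know which changes of topology can occur, and what kind of singularity each of them requires.

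White [Whi95] found restrictions which hold for every level set flow. In $\mathbb R^3$ they prevent the genus from increasing, but in higher dimensions they leave room for new homology to appear. Diederen [Die26] recently constructed a mean convex sphere which passes through a single $\mathbb R^p\times\mathbb S^{q-1}$ bubble-sheet singularity and becomes $\mathbb S^{p-1}\times\mathbb S^q$. For mean convex flows, White [Whi13] identified the cylinders which must be present when the topology changes in a given degree. More precise descriptions are now available when all singularities are multiplicity one cylinders [SWX25, BSW26, DHS26]. In general dimension, however, it is not known that this holds even for generic initial data. A tangent flow may be non-cylindrical and may itself have a large singular set, and the level set flow may fatten.

In this paper we show that the restrictions found in the mean convex case hold for all flows, once they are expressed in terms of Gaussian density. Let $\lambda$ denote the entropy (see Section 2.1) and set
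$$\Lambda_k=\lambda(\mathbb R^k\times\mathbb S^{n-k}),\qquad 1<\Lambda_0<\Lambda_1<\dots<\Lambda_{n-1}=\sqrt{2\pi/e}<2 .$$
Let $W\subset\mathbb R^{n+1}\times[0,\infty)$ be the complement of the spacetime track of the level set flow of $M_0$. We write $W[a,b]$ for the part of $W$ with $a\le t\le b$, and $W[t]$ for a time slice. Our main result is the following.

**Theorem 1.1.** *Let $M_0\subset\mathbb R^{n+1}$ be a smooth, closed, embedded hypersurface, let $1\le k\le n-1$ and let $0\le a<b$. Suppose that one of the following statements fails:*

1. *the pair $(W[a,b],W[a])$ is $(n-k+1)$-connected;*
2. *$H_j(W[a,b],W[b])=0$ for all $j\ge k$, with any coefficients.*

*Then there is an integral Brakke flow, starting from $M_0$ and supported in $\partial W$, which has Gaussian density at least $\Lambda_k$ at some point $(x_0,t_0)$ with $t_0\in[a,b]$ and $t_0>0$.*

Statements (1) and (2) are what one would obtain if all singularities were cylinders $\mathbb R^j\times\mathbb S^{n-j}$ with $j<k$. The constant is sharp. In the example of [Die26] with $p=k$, statement (2) fails across a single singular point of density exactly $\Lambda_k$. Theorem 1.1 tells us, in particular, when an increase in topological complexity is impossible.

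**Corollary 1.2.** *Let $1\le k\le n-1$ and $k-1\le j\le n-k+1$. If $\lambda(M_0)<\Lambda_k$, then the $j$th Betti number of $W[t]$ is non-increasing in $t$. The same holds for $t$ near the first singular time if all Gaussian densities at that time are less than $\Lambda_k$.*

Thus, for $n\ge3$, none of the Betti numbers $b_1,\dots,b_{n-1}$ can increase along a flow whose entropy is below that of the bubble-sheet $\mathbb R^2\times\mathbb S^{n-2}$. Running the flow until it vanishes gives a result about the initial hypersurface itself.

**Theorem 1.3.** *Let $M\subset\mathbb R^{n+1}$ be a smooth, closed, connected, embedded hypersurface with $\lambda(M)\le\Lambda_k$, where $1\le k\le n-1$. Then there is a finite complex $Z$, obtained from $M$ by attaching cells of dimension at least $n-k+2$, such that the inclusion $M\to Z$ factors up to homotopy through a finite complex of dimension at most $k-1$.*

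**Corollary 1.4.** *Let $M\subset\mathbb R^{n+1}$, $n\ge2$, be a smooth, closed, connected, embedded hypersurface.*

- *(a) If $1\le k\le n/2$ and $H_j(M;\mathbb Z)\ne0$ for some $k\le j\le n-k$, then $\lambda(M)>\Lambda_k$.*
- *(b) If $1\le k\le n-1$ and some map from $M$ to an aspherical complex is non-zero on $H^j$ for some $j\ge k$, then $\lambda(M)>\Lambda_k$. In particular, if $M$ is aspherical, then $\lambda(M)>\sqrt{2\pi/e}$.*
- *(c) If $n\ge3$ and $\pi_1(M)$ is not free, then $\lambda(M)>\Lambda_2$.*

*None of these constants can be increased.*

These results relate to earlier work in two ways. Firstly, Theorem 1.1 removes mean convexity from the theorem of [Whi13] in Euclidean space. The unconditional results of [Whi95] correspond to the value $k=n$.

Secondly, Corollary 1.4 extends to all degrees the inequality $\lambda(M)\ge\Lambda_0$, which was conjectured by Colding, Ilmanen, Minicozzi and White [CIMW13] and proved by Bernstein and Wang [BW16] and Zhu [Zhu20]. Bernstein and Wang [BW17, BW18] treated the threshold $\Lambda_1$ in $\mathbb R^3$ and $\mathbb R^4$. The theory of generic low entropy flows [CCMS24, CMS23] gives finer, smooth conclusions in low dimensions, and conditional ones in higher dimensions. Hershkovits and White [HW19] proved sharp homological bounds in all dimensions for closed self-shrinkers. As far as we know, the bounds above are new for general hypersurfaces in general dimension.

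### 1.1. Overview

We do not perturb the singularities away. Instead we use the approximation of Evans and Spruck [ES91], which replaces the flow by a smooth flow of graphs in $\mathbb R^{n+2}$ (see also [SS14]). The topology of a horizontal slice changes only at critical points of the graph function. We follow a slice whose height drifts slowly in time, so that only critical points moving at a definite speed can attach cells. This is similar in spirit to Struwe's monotonicity trick [Str88].

At such a point, a blow-up is an ancient flow satisfying $|A|\le Cv$, where $v$ is the vertical component of the normal. This bound plays the role that $|A|\le CH$ plays in [Whi15]. Near a non-cylindrical shrinker, positive Jacobi fields grow faster than the curvature does, which is the mechanism behind [CM12, CCMS24, CMS23]. We use this to show that the ancient flow is asymptotic to a cylinder. It is then convex by a theorem of Bamler and Lai, and its entropy bounds the index of the critical point.

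Section 2 collects background material and sets up the approximation. In Section 3 we prove the Liouville theorem for ancient graphs, and in Section 4 we apply it to critical points. The results stated above are proved in Section 5.

## 2. Preliminaries

Throughout we write $N=n+1$.

### 2.1. Gaussian density and blow-downs

For a hypersurface or integral varifold $\Sigma$ of dimension $p$ in $\mathbb R^{p+1}$, let
$$\rho_{y,t}(x)=(4\pi t)^{-p/2}e^{-|x-y|^2/4t},\qquad F_{y,t}(\Sigma)=\int_\Sigma\rho_{y,t},\qquad \lambda(\Sigma)=\sup_{y,\ t>0}F_{y,t}(\Sigma).$$
The entropy $\lambda$ is unchanged by taking a product with a line, and it is continuous under smooth convergence of closed hypersurfaces. Stone [Sto94] showed that $\lambda(\mathbb S^m)$ is strictly decreasing in $m$, which gives the ordering of the $\Lambda_k$.

For a flow $\{\Gamma_t\}$ and a point $X=(y,t)$, set $\Theta(X,r)=F_{y,r^2}(\Gamma_{t-r^2})$. By Huisken's monotonicity formula [Hui90, EH89] this is non-decreasing in $r$. Its limit as $r\to0$ is the *Gaussian density* at $X$. If the flow is smooth, $X$ lies on it, and $\phi\ge0$ is bounded with $(\partial_t-\Delta)\phi\le0$, then the same formula gives
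$$\phi(X)\le\int_{\Gamma_{t-r^2}}\phi\,\rho_{y,r^2}.\tag{2.1}$$

Now let $\{\Gamma_t\}$ be a smooth ancient flow of properly embedded hypersurfaces in $\mathbb R^{N+1}$ with finite entropy $\sup_t\lambda(\Gamma_t)$, and let
$$\hat\Gamma_\tau=e^{\tau/2}\,\Gamma_{-e^{-\tau}}$$
be the rescaled flow. Any sequence $\tau_i\to-\infty$ has a subsequence along which $\hat\Gamma_{\tau_i+\tau}$ converges, for every $\tau$, to a fixed integral varifold $\Sigma$ which is stationary for $F_{0,1}$. We call $\Sigma$ a *blow-down*. For every $X$ we have
$$F_{0,1}(\Sigma)=\lim_{r\to\infty}\Theta(X,r)=\sup_t\lambda(\Gamma_t).\tag{2.2}$$
The convergence is smooth near regular points of multiplicity one [Bra78, Whi05]. We need one deep result about such flows.

**Theorem 2.1** (Bamler–Lai [BL25b, Theorem 1.2]). *If a blow-down of $\{\Gamma_t\}$ is a multiplicity one cylinder $\mathbb R^{N-m}\times\mathbb S^m$ with $1\le m\le N-1$, then each $\Gamma_t$ bounds a convex set.*

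This is part of their classification of asymptotically cylindrical flows. It is enough to assume that one blow-down is a cylinder, because cylindrical blow-downs are unique [CM15, BL25a].

### 2.2. Level set flow and its approximation by graphs

Let $d$ be the signed distance to $M_0$, positive near infinity. Fix $\delta_0>0$ such that $d$ is smooth on $\{|d|<5\delta_0\}$, and write $M^s=\{d=s\}$. Let $u_0=\chi(d)$, where $\chi$ is smooth and non-decreasing, $\chi(s)=s$ for $|s|\le3\delta_0$, and $\chi$ is locally constant for $|s|\ge4\delta_0$. Outside a compact set, $u_0$ equals a constant $c_0\ge3\delta_0$.

Let $u$ be the viscosity solution of the level set equation with initial datum $u_0$ [ES91]. Then $W=W^+\cup W^-$, where $W^\pm=\{\pm u>0\}$. By comparison with a shrinking sphere, $u(\cdot,t)\equiv c_0$ for large $t$.

For $0<\varepsilon<1$, let $U=U^\varepsilon$ be the smooth bounded solution of
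$$U_t=\Big(\delta_{ij}-\frac{U_iU_j}{\varepsilon^2+|DU|^2}\Big)U_{ij},\qquad U(\cdot,0)=u_0,\tag{2.3}$$
where $D$ denotes the spatial derivative. The graphs
$$\Gamma^\varepsilon_t=\{(x,z)\in\mathbb R^N\times\mathbb R:\ \varepsilon z=U(x,t)\}$$
move by mean curvature for all time, with bounded gradient and curvature for each fixed $\varepsilon$ [EH89, ES91]. Let $e$ be the vertical unit vector, $\nu$ the upward normal and $v=\langle\nu,e\rangle$. Then
$$(\partial_t-\Delta)v=|A|^2v.\tag{2.4}$$

**Lemma 2.2.** *Fix $b>0$. The following statements hold.*

- *(a) We have $0\le c_0-U^\varepsilon\le Ce^{t-|x|}$ with $C$ independent of $\varepsilon$, and $U^\varepsilon\to u$ uniformly on $\mathbb R^N\times[0,b]$.*
- *(b) On $\Gamma^\varepsilon_t$ we have $|A|\le C_0v/\varepsilon$, where $C_0=\sup|D^2u_0|$.*
- *(c) As $\varepsilon\to0$, uniformly for $0<t\le b$ and for $Y=(y,z)$ with $|\varepsilon z|\le2\delta_0$,*
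$$F_{Y,t}(\Gamma_0^\varepsilon)\le\sup_{|s|\le3\delta_0}F_{y,t}(M^s)+o(1),\qquad\int_{\Gamma_0^\varepsilon}v\,\rho_{Y,t}=o(1).$$

*Proof.* (a) The function $c_0-U$ solves a linear equation $\phi_t=a^{ij}\phi_{ij}$ with $0\le(a^{ij})\le I$. For each unit vector $\omega$, the function $Ce^{t-x\cdot\omega}$ is a supersolution, and the bound follows from the maximum principle. Locally uniform convergence is proved in [ES91, Section 4], and the bound makes it uniform.

(b) The inequality holds at $t=0$. Ecker and Huisken [EH89, Section 4] showed that $\sup|A|/v$ does not increase.

(c) In the slab where the height $\zeta$ satisfies $|\varepsilon\zeta|<3\delta_0$, the initial graph is $\{d(x)=\varepsilon\zeta\}$. There $v\le\varepsilon$, and by the coarea formula the contribution to $F_{Y,t}$ is
$$\sqrt{1+\varepsilon^2}\int_{|\varepsilon\zeta|<3\delta_0}(4\pi t)^{-1/2}e^{-(\zeta-z)^2/4t}\,F_{y,t}(M^{\varepsilon\zeta})\,d\zeta .$$
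The rest of the graph lies at vertical distance at least $\delta_0/\varepsilon$ from $Y$, and its area element is at most $C\varepsilon^{-1}dx$. It contributes at most $C\varepsilon^{-1}t^{-1/2}e^{-\delta_0^2/(4\varepsilon^2t)}$, which tends to zero uniformly. Since the $M^s$ have uniformly bounded entropy, both claims follow. ∎

Together with the monotonicity formula, (c) bounds the area ratios of $\Gamma_t^\varepsilon$ in the region $|\varepsilon z|\le2\delta_0$, at bounded times and scales, independently of $\varepsilon$.

### 2.3. Morse theory for a moving region

**Lemma 2.3.** *Let $f$ be a continuous function on $\mathbb R^N\times[a,b]$ which has compact zero set and is smooth near it. There are arbitrarily small, smooth, compactly supported perturbations $\tilde f$ of $f$ for which $V=\{\tilde f\ge0\}$ has the following properties.*

- *(i) Suppose $D^2f$ has at least $p$ positive eigenvalues wherever $f=0$, $Df=0$ and $f_t\ge0$. Then, up to homotopy, $V$ is obtained from $V[a]$ by attaching finitely many cells of dimension at least $p$.*
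- *(ii) Suppose $D^2f$ has at least $p$ negative eigenvalues wherever $f=0$, $Df=0$ and $f_t\le0$. Then, up to homotopy, $V$ is obtained from $V[b]$ by attaching finitely many cells of dimension at most $N-p$.*

*Proof.* Take $\tilde f=f-\xi\cdot x-c$ near the zero set, with the perturbation cut off further away. For small $(\xi,c)$ the hypotheses persist, by compactness.

The solutions of $\tilde f=0$, $D\tilde f=0$ are the preimages of $(\xi,c)$ under the map $(x,t)\mapsto(Df,\,f-x\cdot Df)$, whose Jacobian determinant is $f_t\det D^2f$. By Sard's theorem we can choose $(\xi,c)$ so that there are finitely many solutions, none with $t\in\{a,b\}$, and so that $\tilde f_t\neq0$ and $\det D^2\tilde f\ne0$ at each of them.

The time function on $V$ then has no interior critical points and is Morse on the hypersurface $\{\tilde f=0\}$. Outside a compact set $V$ is a product. We apply Morse theory for manifolds with boundary (see e.g. [Lau11]). At a critical point with $\tilde f_t<0$, the vector $-\partial_t$ points into $V$, and the homotopy type of $V[a,t]$ does not change. At a critical point with $\tilde f_t>0$, the region is locally $\{t\ge h(x)\}$, where $D^2h=-D^2\tilde f/\tilde f_t$ at the point. One cell is attached, and its dimension is the number of positive eigenvalues of $D^2\tilde f$. This proves (i), and (ii) follows by reversing time. ∎

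## 3. Ancient graphical flows

In this section we consider a smooth ancient flow $\{\Gamma_t\}$ of properly embedded hypersurfaces in $\mathbb R^{N+1}$. We assume that it has a unit normal $\nu$ such that $v=\langle\nu,e\rangle$ satisfies
$$|A|\le C_0v,\qquad\text{and that}\qquad\sup_t\lambda(\Gamma_t)<2 .\tag{3.1}$$
The main result of the section is the following Liouville theorem.

**Proposition 3.1.** *Suppose that $\{\Gamma_t\}$ satisfies (3.1) and is not a static hyperplane. Then it has a blow-down $\mathbb R^{N-m}\times\mathbb S^m$ with $1\le m\le N-1$, and at every point $A$ is semi-definite of rank at least $m+1$.*

We assume the hypotheses of the proposition for the rest of the section. We begin with some properties shared by all blow-downs.

**Lemma 3.2.** *Every blow-down $\Sigma$ has multiplicity one, its singular set has dimension at most $N-3$, and its regular set is connected and not flat.*

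*Proof.* All densities of $\Sigma$ and of its iterated tangent cones are less than $2$, so they have multiplicity one. These cones are limits of rescalings of a smooth flow without boundary. By [Whi09], none of them is a union of an odd number of half-hyperplanes meeting along their common boundary. Four or more half-hyperplanes would have density at least $2$. So a cone which splits off $\mathbb R^{N-1}$ is a hyperplane. The cross-section of a cone which splits off $\mathbb R^{N-2}$ therefore has a smooth link in $\mathbb S^2$. This link is a great circle, so the cone is again a hyperplane. The dimension bound follows from Allard's theorem and dimension reduction [Sim83].

In particular the singular set has zero capacity. Cutting off near it shows that each component of $\operatorname{reg}\Sigma$ is stationary for $F_{0,1}$ on its own. By the monotonicity formula each component has $F_{0,1}\ge1$, so there is only one.

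If this component were flat, $\Sigma$ would be a hyperplane by the constancy theorem. Then (2.2) and the equality case of the monotonicity formula would make the flow a static hyperplane. ∎

We now use the bound $|A|\le C_0v$ to select a special blow-down. Write $\rho=\rho_{0,1}$ and $\mathcal L=\Delta-\frac12\langle x,\nabla\,\cdot\,\rangle$.

**Lemma 3.3.** *There is a blow-down $\Sigma$ such that*
$$\int_\Sigma\big(|A|^2-\tfrac12\big)\phi^2\rho\le\int_\Sigma|\nabla\phi|^2\rho\qquad\text{for all }\phi\in C_c^\infty(\operatorname{reg}\Sigma).\tag{3.2}$$

*Proof.* Regard $w=e^{-\tau/2}v$ as a function on $\hat\Gamma_\tau$, and let $A$ now denote the second fundamental form of $\hat\Gamma_\tau$. By (2.4) and (3.1),
$$\partial_\tau w=\mathcal Lw+\big(|A|^2-\tfrac12\big)w,\qquad|A|\le C_0w.\tag{3.3}$$

Every blow-down has a regular point at which $A\ne0$, and the convergence is smooth near that point. Arguing by contradiction, we find $\sigma>0$ and, for all sufficiently negative $\tau$, points $x(\tau)\in\hat\Gamma_\tau$ with
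$$|x(\tau)|\le\sigma^{-1},\qquad|A|(x(\tau))\ge\sigma,\qquad|A|\le\sigma^{-1}\ \text{ on }\hat\Gamma_\tau\cap B_\sigma(x(\tau)).$$
By (3.3), the function $g(\tau)=w(x(\tau),\tau)$ is bounded below by $\sigma/C_0$. For large $i$ we can therefore choose $\tau_i\le-i$ with $g(\tau_i)\le2\inf_{\tau\le-i}g(\tau)$. This gives
$$g(\tau_i-T)\ge\tfrac12g(\tau_i)\qquad\text{for all }T\ge0.\tag{3.4}$$
Let $\Sigma$ be a blow-down along a subsequence of $\tau_i$.

Suppose $y$ is a limit point of $x(\tau_i-T)$ for some $T\ge0$. In $B_\sigma(y)$ the varifold $\Sigma$ is a limit of hypersurfaces with bounded curvature, and it has density less than $2$, so it is regular there. Hence all such points $y$ lie in one compact set $G\subset\operatorname{reg}\Sigma$, independent of $T$.

The functions $w_i(\cdot,\tau)=w(\cdot,\tau_i+\tau)/g(\tau_i)$ are non-negative solutions of (3.3), and they equal $1$ at $(x(\tau_i),0)$. Since $\operatorname{reg}\Sigma$ is connected, the parabolic Harnack inequality bounds them on compact subsets of $\operatorname{reg}\Sigma\times(-\infty,0)$. A subsequence converges smoothly to a non-negative solution $w_\infty$ of the equation in (3.3) on $\operatorname{reg}\Sigma\times(-\infty,0)$. By (3.4),
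$$\max_Gw_\infty(\cdot,-T)\ge\tfrac12\qquad\text{for all }T>0.$$

Suppose that (3.2) fails. Then some smooth domain $\mathcal D\Subset\operatorname{reg}\Sigma$ has a first Dirichlet eigenfunction $0<\varphi\le1$ with
$$\mathcal L\varphi+\big(|A|^2-\tfrac12\big)\varphi=\mu\varphi,\qquad\mu>0.$$
The equation on $\Sigma$ does not depend on time. So the Harnack inequality gives $c>0$, independent of $T>2$, such that $w_\infty(\cdot,1-T)\ge c$ on $\mathcal D$. By the maximum principle,
$$w_\infty(\cdot,-1)\ge c\,e^{\mu(T-2)}\varphi\quad\text{on }\mathcal D.$$
Letting $T\to\infty$ gives a contradiction. ∎

The next step follows the classification of stable shrinkers by Colding and Minicozzi [CM12] and its singular version due to Zhu [Zhu20]. We include the argument in the form we need.

**Lemma 3.4.** *A blow-down which satisfies (3.2) is $\mathbb R^{N-m}\times\mathbb S^m$ for some $1\le m\le N$.*

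*Proof.* The iterated tangent cones of $\Sigma$ have multiplicity one, so (3.2) passes to their regular sets and becomes the usual stability inequality. By Simons' theorem [Sim68] and dimension reduction, $\operatorname{sing}\Sigma$ has dimension at most $N-7$, and is empty if $N<7$.

Since the singular set has zero capacity, (3.2) holds for all compactly supported Lipschitz functions on $\mathbb R^{N+1}$. It follows that $\int|A|^2\rho<\infty$, and that
$$\int_{\Sigma\cap B_r(y)}|A|^2\le C_Rr^{N-2}\qquad\text{for }|y|\le2R,\ r\le1.\tag{3.5}$$

On $\operatorname{reg}\Sigma$ we have the Simons identity $\frac12\mathcal L|A|^2=|\nabla A|^2+\frac12|A|^2-|A|^4$. Let $\phi$ be Lipschitz with compact support in $\operatorname{reg}\Sigma$. We integrate the identity against $\phi^2\rho$ and add (3.2) applied to $|A|\phi$. This gives
$$\int\phi^2\big(|\nabla A|^2-|\nabla|A||^2\big)\rho\le\int|A|^2|\nabla\phi|^2\rho.\tag{3.6}$$

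Cover $\operatorname{sing}\Sigma\cap\overline B_{2R}$ by finitely many small balls $B_{r_j}$ with $\sum r_j^{N-4}$ as small as we like. Take $\phi$ to be the minimum of standard cut-off functions vanishing on these balls and of one vanishing outside $B_{2R}$. By (3.5), the right hand side of (3.6) is at most
$$C_R\sum r_j^{N-4}+CR^{-2}\int|A|^2\rho .$$
Refining the cover and then letting $R\to\infty$, we find that $|\nabla A|=|\nabla|A||$ wherever $A\neq0$.

On a small open set where $A\ne0$, this means that $\nabla A=\alpha\otimes A$ with $\alpha=d\log|A|$. So $A/|A|$ is parallel, and the Codazzi equations give $\alpha_iA_{jl}=\alpha_jA_{il}$. There are two cases.

If $A$ has rank at least two, then $\alpha=0$ and $A$ is parallel. The open set is then part of a round sphere or cylinder [Law69]. Since $\operatorname{reg}\Sigma$ is connected and analytic, it lies in that sphere or cylinder, and the constancy theorem finishes the proof.

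If $A$ has rank one, then its kernel is parallel, and so is a fixed $(N-1)$-dimensional subspace $P\subset\mathbb R^{N+1}$. By analyticity, $P$ is tangent to $\Sigma$ at every regular point. The first variation formula then shows that $\Sigma$ is invariant under translations along $P$. The singular set is invariant too, so it is empty by the dimension bound. Thus $\Sigma$ is the product of $P$ with a complete embedded shrinking curve which is not a line. This curve is a circle [AL86]. ∎

*Proof of Proposition 3.1.* We first observe that no component of $\Gamma_t$ has the form $\mathbb R^l\times\Gamma'$ with $\Gamma'$ closed. Indeed, the Gauss map of $\Gamma'$ is onto, so $v\ge0$ would force $v\equiv0$ on this component. Then $A\equiv0$ by (3.1), which is impossible.

By Lemmas 3.3 and 3.4, some blow-down is $\mathbb R^{N-m}\times\mathbb S^m$. The observation rules out $m=N$. By Theorem 2.1 the flow is convex, so $A$ is semi-definite.

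Suppose that $A$ has a kernel of dimension $l$ at some point. By Hamilton's strong maximum principle [Ham86], $\Gamma_t$ splits off a fixed factor $\mathbb R^l$ for all sufficiently negative $t$. So does the blow-down, and hence $l\le N-m$. If $l=N-m$, then the other factor converges to a sphere after rescaling, contrary to the observation. Therefore the rank $N-l$ is at least $m+1$. ∎

## 4. Fast critical points

We return to the functions $U^\varepsilon$, and fix $1\le k\le n-1$.

**Definition 4.1.** Let $\kappa>0$. A point $(x,t)$ is a *$\kappa$-fast critical point* of $U^\varepsilon$ if at that point
$$|U^\varepsilon|\le\delta_0,\qquad DU^\varepsilon=0,\qquad|U^\varepsilon_t|\ge\kappa.$$
It is *exceptional* if fewer than $n-k+2$ eigenvalues of $D^2U^\varepsilon$ have the same strict sign as $U^\varepsilon_t$.

We show that exceptional points can only occur where the Gaussian density is large.

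**Proposition 4.2.** *Fix $\kappa,b>0$. Let $\varepsilon_i\to0$, and let $(x_i,t_i)$ be exceptional $\kappa$-fast critical points of $U^{\varepsilon_i}$ with $t_i\le b$. Let $X_i=(Y_i,t_i)$ be the corresponding points of the flows $\Gamma^{\varepsilon_i}_t$. Then $t_i/\varepsilon_i^2\to\infty$, and*
$$\liminf_{i\to\infty}\Theta(X_i,r_i)\ge\Lambda_k$$
*for any radii with $r_i^2\le t_i$ and $r_i/\varepsilon_i\to\infty$.*

*Proof.* We have $t_i>0$, since $|Du_0|=1$ where $|u_0|\le\delta_0$. By (2.4) and Lemma 2.2(b), the function $e^{-C_0^2t/\varepsilon^2}v$ is a subsolution of the heat equation on $\Gamma_t^\varepsilon$. Since $v(X_i)=1$, inequality (2.1) and Lemma 2.2(c) give
$$e^{-C_0^2t_i/\varepsilon_i^2}\le\int_{\Gamma_0^{\varepsilon_i}}v\,\rho_{Y_i,t_i}\to0 .$$
This proves the first claim.

Suppose that $\Theta(X_i,r_i)\le\Lambda<\Lambda_k$ along a subsequence. Consider the rescaled flows
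$$\varepsilon_i^{-1}\big(\Gamma^{\varepsilon_i}_{t_i+\varepsilon_i^2t}-Y_i\big).$$
They satisfy $|A|\le C_0v\le C_0$ and have locally uniformly bounded area ratios. By interior derivative estimates, a subsequence converges smoothly to a properly immersed flow $\{\Gamma_t\}_{t\in\mathbb R}$ of finite entropy, with $|A|\le C_0v$.

By monotonicity, the limit satisfies $\Theta((0,0),r)\le\Lambda$ for all $r$. So its entropy is at most $\Lambda<2$, as in (2.2). In particular it is embedded with multiplicity one, and (3.1) holds.

At the origin, the $i$th rescaled graph has a horizontal tangent plane, and its second fundamental form is $D^2U^{\varepsilon_i}(x_i,t_i)$. By (2.3), the trace of this matrix is $U_t^{\varepsilon_i}(x_i,t_i)$, which has absolute value at least $\kappa$. So the limit is not a hyperplane, and Proposition 3.1 applies.

The blow-down has entropy $\lambda(\mathbb S^m)\le\Lambda<\lambda(\mathbb S^{n-k})$, so $m\ge n-k+1$. Hence the limit of the matrices $D^2U^{\varepsilon_i}(x_i,t_i)$ is semi-definite of rank at least $n-k+2$. Its non-zero eigenvalues have the sign of its trace. This means that $(x_i,t_i)$ is not exceptional for large $i$, which is a contradiction. ∎

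**Corollary 4.3.** *In the situation of Proposition 4.2,*
$$\sup_{|s|\le3\delta_0}\lambda(M^s)\ge\Lambda_k .$$
*Moreover, $t_i\ge t_*$ for large $i$, where $t_*>0$ depends only on $M_0$ and $\delta_0$.*

*Proof.* Take $r_i^2=t_i$. By Lemma 2.2(c),
$$\liminf_{i\to\infty}\ \sup_{|s|\le3\delta_0}F_{x_i,t_i}(M^s)\ge\Lambda_k .$$
This gives the first claim. The second follows because $\sup_{y,s}F_{y,t}(M^s)\to1<\Lambda_0$ as $t\to0$. ∎

## 5. Change in topology

We now combine Proposition 4.2 with Lemma 2.3. The functions to which we apply the lemma have the form
$$f=\pm U^\varepsilon-\ell(t),\qquad|\ell|\le\delta_0,\qquad\ell'\equiv\kappa\ \text{ or }\ \ell'\equiv-\kappa,\tag{5.1}$$
near each point of their zero set. The sign in front of $U^\varepsilon$ may vary from one component of the zero set to another. The zero sets are compact by Lemma 2.2(a).

**Lemma 5.1.** *Let $f$ be such a function on $\mathbb R^N\times[a,b]$, and suppose that its zero set contains no exceptional $\kappa$-fast critical point. Let $V$ be the region given by Lemma 2.3. Then, up to homotopy:*

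- *(a) if $\ell'\equiv\kappa$, then $V$ is obtained from $V[a]$ by attaching cells of dimension at least $n-k+2$;*
- *(b) if $\ell'\equiv-\kappa$, then $V$ is obtained from $V[b]$ by attaching cells of dimension at most $k-1$.*

*Proof.* In case (a), a point with $f=0$, $Df=0$ and $f_t\ge0$ has $\pm U_t\ge\kappa$. It is therefore a $\kappa$-fast critical point, and $D^2f=\pm D^2U$ has at least $n-k+2$ positive eigenvalues there.

In case (b), a point with $f=0$, $Df=0$ and $f_t\le0$ has $\pm U_t\le-\kappa$, so $D^2f$ has at least $n-k+2$ negative eigenvalues. Both claims now follow from Lemma 2.3, since $N-(n-k+2)=k-1$. ∎

### 5.1. Topology of the complement

*Proof of Theorem 1.1.* The failure of (1) or (2) occurs in $W^+$ or in $W^-$. We treat $W^+$; for $W^-$, replace $u$ and $U$ by their negatives.

If (1) fails, there is a map $(D^j,\partial D^j)\to(W^+[a,b],W^+[a])$ with $j\le n-k+1$ which cannot be deformed into $W^+[a]$ relative to its boundary. If (2) fails, there is a non-trivial relative cycle of $(W^+[a,b],W^+[b])$ in some degree $j\ge k$. In either case let $K$ be its compact image.

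**Step 1: Existence of exceptional points.** Let $\delta\le\delta_0/3$ be so small that $u\ge5\delta$ on $K$, and set $\kappa=\delta/(b-a)$. Define $f=U^\varepsilon-\ell$, where
$$\ell(t)=2\delta+\kappa(t-a)\ \text{ if (1) fails},\qquad\ell(t)=3\delta-\kappa(t-a)\ \text{ otherwise}.$$
For small $\varepsilon$ we have $|U^\varepsilon-u|<\delta/2$ on $\mathbb R^N\times[0,b]$. Then
$$K\subset\{f\ge\delta\}\subset\{f\ge-\delta\}\subset W^+[a,b],$$
so we may arrange that $K\subset V\subset W^+[a,b]$ in Lemma 2.3.

If $\{f=0\}$ contained no exceptional $\kappa$-fast critical point, Lemma 5.1 would show that our map or cycle is trivial in $V$, and hence in $W^+[a,b]$. So for every small $\varepsilon$ there is an exceptional $\kappa$-fast critical point with $t\in[a,b]$ and $2\delta\le U^\varepsilon\le3\delta$. By Corollary 4.3 and Proposition 4.2, for small $\varepsilon$ the corresponding point $X$ of the graph has $t\ge t_*$ and $\Theta(X,\sqrt\varepsilon)\ge\Lambda_k-\delta$.

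**Step 2: Passing to a Brakke flow.** Take $\delta_i\to0$, and choose $\varepsilon_i\le\delta_i^2$ small enough for Step 1 to apply. Write the resulting points as $X_i=((x_i,z_i),t_i)$. By Lemma 2.2(a), we may assume that $(x_i,t_i)\to(x_0,t_0)$, where $t_0\in[a,b]$ and $t_0\ge t_*$.

By the compactness theorem for integral Brakke flows [Ilm94], a subsequence of the flows $\Gamma_t^{\varepsilon_i}-z_ie$ converges to an integral Brakke flow $\{\bar\mu_t\}_{0\le t\le b}$ in $\mathbb R^{N+1}$. Its initial datum is $M_0\times\mathbb R$. Since $\Theta(X_i,\sqrt{\varepsilon_i})\ge\Lambda_k-\delta_i$, the monotonicity formula shows that its Gaussian density at $((x_0,0),t_0)$ is at least $\Lambda_k$.

It remains to split off the vertical direction. Fix $R>0$. For large $i$, the part of $\Gamma_t^{\varepsilon_i}$ with $|z-z_i|\le R$ lies over the set $\{0<u(\cdot,t)<5\delta_i\}$. This has two consequences. Firstly, the limit is supported in $\partial W^+\times\mathbb R$. Secondly, since $v$ is the Jacobian of the vertical projection,
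$$\int_{\Gamma_t^{\varepsilon_i}\cap\{|z-z_i|\le R\}}v\ \le\ \big|\{0<u(\cdot,t)<5\delta_i\}\big|\ \to\ 0 .$$

For almost every $t$, a subsequence of the time slices converges to $\bar\mu_t$ as varifolds. So the tangent planes of $\bar\mu_t$ contain $e$. The mean curvature vector of an integral varifold is normal [Bra78], and therefore
$$\int\partial_z\psi\,d\bar\mu_t=\int\operatorname{div}_{\bar\mu_t}(\psi e)\,d\bar\mu_t=0$$
for every test function $\psi$. Thus $\bar\mu_t$ is invariant under vertical translation for almost every $t$.

As in [Ilm94, Section 8], integrating out the variable $z$ gives an integral Brakke flow $\{\mu_t\}$ in $\mathbb R^{n+1}$ with $\bar\mu_t=\mu_t\times dz$ for almost every $t$. It starts from $M_0$, is supported in $\partial W^+$, and has density at least $\Lambda_k$ at $(x_0,t_0)$. ∎

*Proof of Corollary 1.2.* A Brakke flow starting from $M_0$ has density at most $F_{x,t}(M_0)\le\lambda(M_0)$ at $(x,t)$. So if $\lambda(M_0)<\Lambda_k$, statements (1) and (2) of Theorem 1.1 hold on every interval $[a,b]$. By (1), the map $H_j(W[a])\to H_j(W[a,b])$ is onto for $j\le n-k+1$. By (2), the map $H_j(W[b])\to H_j(W[a,b])$ is injective for $j\ge k-1$. This proves the first claim.

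Now let $t_0$ be the first singular time. As $t\uparrow t_0$, the compact sets $\{x:F_{x,t_0-t}(M_t)\ge\Lambda_k\}$ decrease, and by assumption their intersection is empty. So one of them is empty, say for $t=t_1$. By continuity, $F_{x,t-t_1}(M_{t_1})<\Lambda_k$ for all $x$ and all $t$ near $t_0$. We conclude by applying the same argument to the flow starting from $M_{t_1}$. ∎

### 5.2. Topology of the initial hypersurface

*Proof of Theorem 1.3.* We may assume that $\lambda(M)<\Lambda_k$. Indeed, suppose that $\lambda(M)=\Lambda_k$, so that $M$ is not a round sphere. If $M$ is not a shrinker about any point, then flowing for a short time strictly decreases its entropy. If it is a shrinker, then a small perturbation does so [CM12, Theorem 0.12].

Set $M_0=M$, and choose $\delta_0$ so small that $\sup_{|s|\le3\delta_0}\lambda(M^s)<\Lambda_k$. Choose $T$ with $u(\cdot,T)\equiv c_0$, and let $\delta=\delta_0/4$ and $\kappa=\delta/T$. By Corollary 4.3 and Lemma 2.2(a), we can fix $\varepsilon$ so small that $U=U^\varepsilon$ has no exceptional $\kappa$-fast critical point with $t\le T$, and so that $U(\cdot,T)>2\delta_0$.

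On $\mathbb R^N\times[0,T]$ consider the functions
$$f'=\delta+\kappa t-|U|,\qquad f''=4\delta-\kappa t-|U| .$$
Both have the form (5.1) near their zero sets, with $\ell'\equiv-\kappa$ for $f'$ and $\ell'\equiv\kappa$ for $f''$. Let $V'$ and $V''$ be the corresponding regions. Since $f''\ge f'+\delta$, for small enough perturbations in Lemma 2.3 we have
$$M\times\{0\}\subset V'\subset V'' .$$

The slice $V'[T]$ is empty. So by Lemma 5.1(b), $V'$ has the homotopy type of a finite complex of dimension at most $k-1$.

The slice $V''[0]$ is a small perturbation of $\{|d|\le4\delta\}$, and deformation retracts onto $M$. So by Lemma 5.1(a), $V''$ is homotopy equivalent, relative to $M$, to a complex $Z$ obtained from $M$ by attaching finitely many cells of dimension at least $n-k+2$. The inclusion of $M$ in $V''$ factors through $V'$, which completes the proof. ∎

*Proof of Corollary 1.4.* Suppose that $\lambda(M)\le\Lambda_k$, and let $Z$ be as in Theorem 1.3.

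(a) The map $H_j(M)\to H_j(Z)$ is injective for $j\le n-k$ and zero for $j\ge k$. So $H_j(M)=0$ for $k\le j\le n-k$.

(b) The attached cells have dimension at least $3$, so any map from $M$ to an aspherical complex extends over $Z$. It therefore factors up to homotopy through a complex of dimension at most $k-1$, and vanishes on $H^j$ for $j\ge k$. If $M$ is aspherical, apply this to the identity map with $k=n-1$.

(c) With $k=2$, the isomorphism $\pi_1(M)\to\pi_1(Z)$ factors through the fundamental group of a graph. So $\pi_1(M)$ is a subgroup of a free group, and is free.

To see that the constants are optimal, let $P\subset\mathbb R^{k+1}\subset\mathbb R^{n+1}$ be an embedded $k$-torus. Let $M_r\cong T^k\times\mathbb S^{n-k}$ be the boundary of its $r$-neighbourhood in $\mathbb R^{n+1}$. These hypersurfaces satisfy the hypotheses of (a), (b) and (c) for the relevant values of $k$, and they are aspherical when $k=n-1$.

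The area of $M_r$ in a ball of radius $R$ is at most $C\min\{R^n,\,r^{n-k}R^k\}$. Consider any sequence $(y_i,t_i,r_i)$ with $r_i\to0$. If $t_i/r_i^2\to\infty$, the area bound gives $F_{y_i,t_i}(M_{r_i})\to0$. If $t_i/r_i^2$ is bounded, then $t_i^{-1/2}(M_{r_i}-y_i)$ subconverges, with bounded area ratios, to a round $\mathbb R^k\times\mathbb S^{n-k}$, a hyperplane or the empty set. Hence $\limsup_{r\to0}\lambda(M_r)\le\Lambda_k$. ∎

**Remark 5.2** (Scope of the argument). We obtain no information about critical points at which $U_t$ is small. The drift of the level $\ell(t)$ prevents them from attaching cells, but they may still change the diffeomorphism type of a slice. This is why our conclusions concern homotopy and homology, and do not describe the flow as a sequence of surgeries. We also do not claim that the singularity found in Theorem 1.1 is itself cylindrical. Finally, the entropy bound in Proposition 3.1 is sharp: the product of the grim reaper with $\mathbb R^{N-1}$ has entropy $2$ and satisfies $|A|=v$, but its second fundamental form has rank one.
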